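\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ee}{\varepsilon}
\newcommand{\ave}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\con}{{}^{\smallfrown}}
\newcommand{\mdhj}{\mathrm{MDHJ}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Subspaces in dense sets of words]{Dense subsets of $[3]^n$ contain combinatorial subspaces of dimension $c\log\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of $[3]^n$ of density $\delta$ contains an $m$-dimensional combinatorial subspace as soon as
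$n\ge\exp\big((3^m\log_2(4/\delta))^C\big)$, where $C$ is an absolute constant. The bound is quasipolynomial in $1/\delta$, with an
exponent that does not depend on $m$, and doubly exponential in $m$. The proof also gives a doubly exponential bound in the
Hales--Jewett Theorem for four letters.
\end{abstract}

\maketitle


\section{Introduction}

Let us first fix the terminology. We write $[k]=\{1,\dots,k\}$, and we call the members of $[k]^n$ \textit{words}. An
\textit{$m$-variable word} is a sequence of length $n$ over $[k]\cup\{v_1,\dots,v_m\}$ in which every $v_j$ occurs. Substituting
letters of $[k]$ for the variables in all possible ways produces an \textit{$m$-dimensional subspace}. When $m=1$ we speak of a
\textit{variable word} $\ell$ and of the \textit{combinatorial line} $\{\ell(1),\dots,\ell(k)\}$. The \textit{density} of
$A\subseteq[k]^n$ is $|A|/k^n$.

By the density Hales--Jewett Theorem of H. Furstenberg and Y. Katznelson \cite{FK}, there is a least integer $\mdhj(k,m,\delta)$ such
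that for $n\ge\mdhj(k,m,\delta)$ every subset of $[k]^n$ of density at least $\delta$ contains an $m$-dimensional subspace. Our main
result estimates these numbers for three letters.
\begin{thm} \label{t1}
There is an absolute constant $C$ such that for every integer $m\ge1$ and every $0<\delta\le1$ we have
\[ \mdhj(3,m,\delta)\le \exp\Big(\big(3^m\log_2(4/\delta)\big)^C\Big). \]
\end{thm}
Thus, for some $c>0$ and all large $n$, a subset of $[3]^n$ of density $\exp(-(\log n)^c)$ contains not only a line but a subspace of
dimension at least $c\log\log n$. The subspace is built one variable at a time, and the set may be thinned out between the steps. This
has the following consequence.
\begin{cor} \label{c2}
There is an absolute constant $C$ such that if $r\ge 2$ and $n\ge 2^{2^{Cr}}$, then every $r$-coloring of $[4]^n$ has a monochromatic
combinatorial line.
\end{cor}
The first bounds in the density Hales--Jewett Theorem are due to Polymath \cite{Pol1}. For lines in $[3]^n$ they are towers of height
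$O(\delta^{-2})$, and in general they are of Ackermann type, as are those of the simpler proof of P. Dodos, V. Kanellopoulos and
K. Tyros \cite{DKT}. Another short proof appears in \cite{HKT}, and S. Shelah \cite{Sh2} has recently announced primitive recursive
bounds. For three letters the best published result is that of A. Bhangale, S. Khot, Y. P. Liu and D. Minzer \cite{BKLM}: density
$(\log\log\log\log n)^{-c}$ forces a line. On the other hand, there are line-free subsets of $[3]^n$ of density
$\exp(-O(\sqrt{\log n}))$ \cite{Pol2}. So, for every $m$, the dependence on $\delta$ in Theorem \ref{t1} is optimal apart from the value
of $C$.

The dependence on $m$ does not come from iterating the case $m=1$. The usual passage from lines to subspaces
\cite[Proposition 3]{DKT} gives a tower whose height grows with $m$, and even an $m$-fold composition of quasipolynomial bounds would
raise $\log(1/\delta)$ to the power $C^m$. The order $\log\log n$ that we obtain is the one obtained for \textit{two} letters by
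D. S. Gunderson, V. R\"{o}dl and A. Sidorenko \cite{GRS}. Similarly, Corollary \ref{c2} gives for four letters a bound of the form proved
by D. Conlon \cite{Co} for three; the argument of \cite{Sh1} gives a tower whose height grows with $r$. For the weaker problem of finding
monochromatic three-dimensional corners, a triply exponential bound is in \cite{JLLOS}.

Our strategy comes from the quasipolynomial corners theorem of M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney \cite{JLLOS},
which builds on work of I. D. Shkredov \cite{Shk} and of Z. Kelley and R. Meka \cite{KM}. One maximizes the relative density of $A$ in an
intersection of three insensitive sets, makes two of these sets pseudorandom, and counts lines. The counting rests on spectral positivity
\cite{KM,KLM} and on the asymmetric relative sifting of \cite{JLLOS}, a form of densification \cite{CFZ}. Lemmas \ref{lpos} and
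\ref{lsift} are our versions of these two tools.

The main difficulty is that there is no group in which to make a set pseudorandom, and we cannot afford to replace $n$ by a power of $n$
at each step. We work instead with approximately multiplicative functions of sets. They are related to the product functions of
\cite{BKLM}, but we construct them directly and with polynomial bounds, by a measurement argument in the spirit of the quantum de Finetti
theorems of \cite{BH}. Once they are available, almost periodicity \cite{CS} and Chang's lemma \cite{Ch} can be combined as in \cite{Sa}.
A second point is that the three insensitive sets are kept when we pass from one variable to the next. Each new variable then only cubes
the relative density.

Two remarks are in order. The constant $C$ is large, since all exponents were chosen for ease of checking. Also, one would like to have
quasipolynomial density bounds for every $k$. We do not achieve this: beyond three letters we prove only Corollary \ref{c2}.


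\section{Background material}

Sets are identified with their indicator functions. We write $x+y$ for the union of two disjoint sets, $x-y$ for $x\setminus y$ when
$y\subseteq x$, and $x\con y$ for the word formed by two words with disjoint domains.

Throughout, $L$ is a sufficiently large integer, $o(1)$ refers to $L\to\infty$ uniformly in all other data, and implied constants are
absolute. We set
\begin{gather*}
K=L^{20},\quad H=K^2,\quad D=H^2,\quad d=H^{51},\quad \eta=2^{-H},\quad \zeta=2^{-H^{70}},\\
\Lambda=2^{H^{130}},\quad \Gamma=2^{H^{170}},\quad \xi=2^{-H^{180}},\quad N=2^{H^{190}},
\end{gather*}
and for $0\le i\le D$ we set $t_i=N^{D+1-i}$ and $\varrho_i=\zeta^{3i+3}$.

A \textit{piece of scale $i$} in a finite set $J$ is a random subset whose size is uniform in $\{1,\dots,t_i\}$ and which is uniformly
distributed given its size. (Randomizing the size is the idea behind the equal-slices measure of \cite{Pol1}.) Several pieces in $J$ have
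independent sizes and are uniformly distributed among \textit{disjoint} sets of these sizes. We use $\ave$ for averages over pieces; in an
inner average, the pieces avoid the sets that are held fixed. Something holds \textit{almost always} if it fails with probability at most
$\xi^c$, where $c>0$ is an absolute constant that may change from one occurrence to the next.

The following lemma says that a random set can be hidden in a much larger piece.
\begin{lem} \label{lhide}
Let $\by=(y_1,\dots,y_s)$ be pieces of scales $i_1,\dots,i_s$ in $J$, where $s\le H^{39}$ and $\sum_l t_{i_l}\le|J|/4$. Let
$\rho=N^{-1/3}$, and let $\bw=(w_0,\dots,w_s)$ be uniformly random disjoint subsets of $J$ of prescribed sizes, with $|w_0|\le\rho|J|$
and $|w_l|\le\rho t_{i_l}$ for $l\ge 1$. If $\psi$ takes values in the unit ball of the complex space $\ell_1^M$, where
$\log M\le\xi^{-10}$, then
\[ \ave_{\bw}\big\|\ave_{\by\subseteq J-\bw}\,\psi(y_1+w_1,\dots,y_s+w_s)-\ave_{\by\subseteq J}\,\psi(\by)\big\|\le N^{-1/20}. \]
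\end{lem}
\begin{proof}
At the cost of a factor $4$ and one more coordinate, we may assume that $\psi$ is the law of a random label $z$. Up to an error $s\rho$ in
total variation, we may first choose the sets $Y_l=y_l+w_l$ as pieces, let $Y_0$ be the rest of $J$, and then choose $w_l\subseteq Y_l$
uniformly. We have to show that $z$ and $\bw$ are nearly independent.

We generate $Y=(Y_l)$ in another way. Choose $p_l\in[0,t_{i_l}/|J|]$ uniformly for $l\ge1$, and put each element of $J$ in $Y_l$ with
probability $p_l$, independently. By the Dirichlet integral, each vector of sizes has probability at most $\prod_l t_{i_l}^{-1}$. Moreover,
$|Y_l|\notin[1,t_{i_l}]$ with probability $O(N^{-1/2})$. So the law of $Y$ changes by $O(sN^{-1/2})$.

Let $Z$ contain each element of $J$ independently with probability $\sqrt\rho$. For $l\ge1$ each value of $|Z\cap Y_l|$ has probability at
most $1/(\sqrt\rho\,t_{i_l})$. Using Chebyshev's inequality for $l=0$, we see that with probability $1-O(s\sqrt\rho)$ every $w_l$ can be
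chosen inside $Z\cap Y_l$. We do so, and otherwise we choose $\bw$ uniformly. By symmetry, $\bw$ is independent of $p=(p_l)$. Given $p$ the
elements are placed independently, and so Shearer's inequality bounds the mutual information:
\[ I(z;\bw)\le I(z;\bw\,|\,p)\le I(z;Y|_Z\,|\,Z,p)\le\sqrt\rho\,\log(M+1). \]
Pinsker's inequality finishes the proof.
\end{proof}
Next we introduce our substitute for Bohr sets.
\begin{defn} \label{dframe}
A \emph{frame of order} $j\le D$ is a pair $(J,\Theta)$, where $|J|\ge\sqrt N\,t_j$ and $\Theta$ is a family of at most $jd$ functions from
$2^J$ to the unit circle, called \emph{characters}, such that
\[ \ave\,|\chi(y+y')-\chi(y)\chi(y')|\le4^j\xi \]
whenever $\chi\in\Theta$ and $y,y'$ are pieces of scales at least $j$.
\end{defn}
In a frame we put $\|y\|=\max_{\chi\in\Theta}|\chi(y)-1|$, with $\|y\|=0$ if $\Theta=\varnothing$. A piece $y$ of scale $i\ge j$ has
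\textit{weight} $\omega(y)=\exp(-\|y\|/\varrho_i)$, and it is \textit{small} if $\|y\|\le\varrho_i/\zeta$. Multiplying the law of a list of
pieces by the product of their weights, and normalizing, we obtain \textit{Bohr pieces}. For these we write $\bE$ and $\bP$.
\begin{lem} \label{lrules}
Let $(J,\Theta)$ be a frame of order $j$. Consider at most $H^{39}$ pieces, of scales at least $j$, and a function $\psi$ with $|\psi|\le1$.
\begin{enumerate}
\item[(a)] The law of $s$ Bohr pieces has density at most $\Lambda^s$ with respect to the law of $s$ pieces.
\item[(b)] Let $\bu,\bw,\by$ be lists of pieces. Let $\by+\bw$ be obtained by adding some (possibly none) of the members of $\bw$ to
members of $\by$, where a piece of scale $i$ may be added only to a piece of scale less than $i$. For almost all $\bu,\bw$, if the added
pieces are small, then
\[ \big|\bE_{\by\subseteq J-\bu-\bw}\,\psi(\bu,\by+\bw)-\bE_{\by\subseteq J-\bu}\,\psi(\bu,\by)\big|\le\zeta. \]
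\item[(c)] Let $R$ be a piece of scale $i<D$, and let $\by$ have scales greater than $i$. For almost all $\bu,R$, the pair $(R,\Theta)$ is
a frame of order $i+1$ and
\[ \big|\bE_{\by\subseteq R}\,\psi(\bu,\by)-\bE_{\by\subseteq J-\bu}\,\psi(\bu,\by)\big|\le\zeta. \]
\item[(d)] Almost always, parts \emph{(a)--(c)} remain true after a uniformly random set of size at most $\xi^{-10}t_j$ is deleted from
$J$. This may be repeated five times.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Cut the circle into arcs of length at most $\varrho_i$, and classify sets by the arcs containing their character values. There are
$M\le2^{H^{126}}$ classes. In a random ordering of $J$, two initial segments with independent uniform lengths in $[1,t_i]$ belong to the
same class with probability at least $1/M$. When the first segment is shorter, the law of this segment and of the difference is dominated
by the law of two pieces $y,y'$. By Definition \ref{dframe} it follows that $\|y'\|\le2\varrho_i$ with probability at least $1/(4M)$.
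Hence $\ave\,\omega\ge2/\Lambda$. By Lemma \ref{lhide}, fixing other pieces almost always changes $\ave\,\omega$ by at most $N^{-1/50}$. So
the product $\Omega$ of $s$ weights has mean at least $\Lambda^{-s}$.

(b) Fix $\bu$, and apply Lemma \ref{lhide} to $\psi\Omega$ and to $\Omega$. This gives the assertion with the weight $\Omega(\by+\bw)$ in
place of $\Omega(\by)$, and with a much smaller error. Now add the pieces one at a time; each addition changes the law of the receiving
piece by at most $1/N$. By Definition \ref{dframe}, for a member $y$ of $\by$ of scale $i$ the quantity $\|y\|$ almost always changes by at
most $2H^{39}\varrho_{i+1}/\zeta=2H^{39}\zeta^2\varrho_i$. So the ratio of the two weights is almost always $1+O(H^{78}\zeta^2)$.

(c) Almost always $|R|\ge\sqrt N\,t_{i+1}$. The law of $(R,\by)$ with $\by\subseteq R$ is within $N^{-1/2}$ of the law of $(R+\sum\by,\by)$
with $\by$ disjoint from $R$. Given a real function $\phi$ with $|\phi|\le 2$, apply Lemma \ref{lhide} to the sign of
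$\ave_{\by\subseteq R}\phi-\ave\phi$, viewed as a function of $R$. We get $\ave_R|\ave_{\by\subseteq R}\phi-\ave\phi|=O(N^{-1/20})$. We use
this for $\psi\Omega$, for $\Omega$, and for the integrands in Definition \ref{dframe}.

(d) The arguments above still work if the two inequalities in Definition \ref{dframe} are relaxed by a factor $2$. By Lemma \ref{lhide}, a
deletion almost always costs a factor at most $1.1$.
\end{proof}
We write $\approx$ for equality up to $\sqrt\zeta$. If there are free variables, the equality is meant to hold almost always, provided that
the pieces to be added are small. All integrands to which Lemma \ref{lrules} will be applied are bounded by $2^{H^{63}}$, so the lemma
yields the following rules, valid up to $\approx$. \textit{We will use them constantly.}
\begin{itemize}
\item It does not matter whether an average avoids pieces on which the integrand does not depend. Hence Bohr pieces may be averaged in any
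order, and the average of a product of functions, each involving only one of the averaged pieces, is the product of the averages.
\item A Bohr piece is \textit{absorbed} by a Bohr piece of lower scale, as in (b). The same holds for $R-\sum\by$, where $R$ is a Bohr piece
and $\by$ are Bohr pieces inside $R$. Indeed, by (a) a Bohr piece of scale $i$ almost always satisfies $\|y\|\le\varrho_i/\sqrt\zeta$, so
all these sets are almost always small.
\item If the integrand does not depend on $R$, then Bohr pieces inside $R$ may be replaced by Bohr pieces in $J$.
\end{itemize}
To \textit{freeze} some pieces means to fix them and delete them from $J$, as permitted by (d).


\section{Preliminary tools}

This section contains the analytic results needed for Theorem \ref{t1}; none of them mentions lines. The first one is an approximate form
of Bochner's theorem, and it is our source of characters. Given $j<D$, a \textit{probe} is defined like a piece, except that its size equals
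$s\in[1,t_{j+1}]$ with probability proportional to $1/s$.
\begin{lem} \label{lboch}
Let $|J|\ge\sqrt N\,t_j/2$, let $h\colon2^J\to[-1,1]$, and let $x$ be a piece of scale $j$. There is $k\le\xi^{-9}$ such that the following
holds for at least $3/4$ of the choices of probes $W_1,\dots,W_k$. Put $J'=J-\sum_iW_i$. There is a finitely supported positive measure
$\sigma$, of mass at most $\ave h(x)^2+\xi^4$, on the functions $\phi\colon2^{J'}\to\mathbb C$ with $|\phi|\le1$, such that for probes
$U,W$ and the piece $x$ in $J'$,
\begin{gather}
\ave_{U,W}\Big|\ave_x\,h(x+U)h(x+W)-\int\phi(U)\overline{\phi(W)}\,d\sigma\Big|\le\xi^4, \label{eb1}\\
\ave_{U,W}\int|\phi(U+W)-\phi(U)\phi(W)|\,d\sigma\le\xi^4. \label{eb2}
\end{gather}
\end{lem}
\begin{proof}
Let $\mathbb I$ be the set of fourth roots of unity. For $y\in\mathbb I^k$ we define $h_y$ recursively, starting from $h$, by
\[ h_{yz}(x)=8^{-1/2}\big(h_y(x)+\bar z\,h_y(x+W_{k+1})\big)\qquad(z\in\mathbb I). \]
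Writing $W_I=\sum_{i\in I}W_i$, we have
\begin{equation} \label{eb3}
\sum_{y\in\mathbb I^k}h_y(x)\overline{h_y(x')}=2^{-k}\sum_{I\subseteq[k]}h(x+W_I)h(x'+W_I).
\end{equation}
In particular, $(h_y(x)\overline{h_y(x')})_y$ lies in the unit ball of $\ell_1$. Set $[U,W]_y=\ave_x\,h_y(x+U)\overline{h_y(x+W)}$ and
$\sigma_y=[\varnothing,\varnothing]_y$. Let $\phi_y(U)$ be the point of the unit disc nearest to $[U,\varnothing]_y/\sigma_y$, or $0$ if
$\sigma_y=0$. For vectors indexed by $y$, let $\sim$ mean that their $\ell_1$-distance, averaged over all the probes, is $O(N^{-1/20})$. By
Lemma \ref{lhide},
\[ |[U,\varnothing]_y|\le\tfrac12\ave_x\big(|h_y(x+U)|^2+|h_y(x)|^2\big)\sim\sigma_y, \]
and so $[U,\varnothing]_y\sim\sigma_y\phi_y(U)$. Let $W=W_{k+1}$. Expanding $h_{yz}$, and using Lemma \ref{lhide} for the first relation, we
get
\begin{equation} \label{eb4}
\begin{gathered}
\sum_z[U,\varnothing]_{yz}\sim[U,\varnothing]_y,\\
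2\sum_zz\,[U,\varnothing]_{yz}=[U+W,\varnothing]_y,\qquad 2\sum_z\bar z\,[U,\varnothing]_{yz}=[U,W]_y .
\end{gathered}
\end{equation}
These hold for $U=\varnothing$ as well. Let $e_k=\ave\sum_y\sigma_y|\phi_y(U)|^2\in[0,1]$. The first relation gives
\[ \ave\sum_{y,z}\sigma_{yz}|\phi_{yz}(U)-\phi_y(U)|^2=e_{k+1}-e_k+O(N^{-1/20}), \]
which is $O(\xi^9)$ for some $k\le\xi^{-9}$. For this $k$ we may replace $[U,\varnothing]_{yz}$ by $\sigma_{yz}\phi_y(U)$ in \eqref{eb4},
with average $\ell_1$-error $O(\xi^{9/2})$. Since $2\sum_zz\sigma_{yz}=[W,\varnothing]_y\sim\sigma_y\phi_y(W)$, we obtain, up to the same
error,
\[ \sigma_y\phi_y(U+W)=\sigma_y\phi_y(U)\phi_y(W)\quad\text{and}\quad[U,W]_y=\sigma_y\phi_y(U)\overline{\phi_y(W)}. \]
Let $\sigma$ give mass $\sigma_y$ to $\phi_y$. By \eqref{eb3} and Lemma \ref{lhide}, we have $\sum_y[U,W]_y\sim\ave_x h(x+U)h(x+W)$ and
$\sum_y\sigma_y\sim\ave h(x)^2$. The lemma now follows from Markov's inequality.
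\end{proof}
We will need to measure how dense a function can become after localization.
\begin{defn} \label{dzoom}
Let $(J,\Theta)$ be a frame of order $j$ and let $2\le k\le D-j$. A \emph{$k$-zoom} is a pair $(X,R)$ of (unweighted) pieces of scales $j$
and $j+k-1$. A \emph{refinement} is a frame of order $j+k$ on $R$ whose characters include the restrictions of those in $\Theta$. For
$f\colon2^J\to[0,\infty)$ and $V\subseteq R$ put
\[ f^+(V)=f(X+V)\quad\text{and}\quad f^-(V)=f(X+R-V). \]
Given a sign, we say that $f$ \emph{reaches $\beta$ with probability $\pi$} if, with probability at least $\pi$, the zoom has a refinement in
which $\bE_Vf^{\pm}(V)\ge\beta$, where $V$ has scale $j+k$. By $v_k^{\pm}(f)$ we denote the supremum of the numbers reached with probability
$\gamma_k=\Gamma^{-k^2}$.
\end{defn}
When no scale is indicated, $\bE f$ denotes the average of $f$ over a Bohr piece whose scale is the order of the frame.
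\begin{lem} \label{lzoom}
\emph{(a)} If $f\le1$ and $\bE f\ge2^{-K}$, then $v_2^+(f)\ge(1-1/L)\bE f$.

\emph{(b)} Outside a set of $k$-zooms of probability at most $\gamma_k/\Gamma$, which we call \emph{exceptional for} $f$, every refinement
satisfies $v_l^+(f^+)\le v^+_{k+l}(f)$ and $v_l^-(f^-)\le v_{k+l}^+(f)$ for all admissible $l$.
\end{lem}
\begin{proof}
(a) Let $X,R$ be Bohr pieces and add no characters. Then $\bE_{X,R}\bE_Vf^+\approx\bE f$. So $\bE_Vf^+\ge(1-1/L)\bE f$ with Bohr probability
at least $2^{-K}/(2L)$, and Lemma \ref{lrules}(a) applies.

(b) If $(X',R')$ is an $l$-zoom inside $R$, then the laws of $(X+X',R')$ and of $(X+R-X'-R',R')$ are within $O(N^{-1/2})$ of the law of a
$(k+l)$-zoom. Suppose that, for some $l$ and some sign, the inequality fails for some refinement with probability at least
$\gamma_k/\Gamma^2$. Then $f$ reaches, with the sign $+$, a number larger than $v_{k+l}^+(f)$ with probability
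$\gamma_k\gamma_l/\Gamma^2-O(N^{-1/2})\ge\gamma_{k+l}$. This is impossible. Now sum over $l$ and the two signs.
\end{proof}
Let $x,z$ be Bohr pieces of given scales. We call a function $g(x,z)\ge0$ \textit{$\beta$-flat} if
\[ \bE\big[(g(x,z)-\beta)\,S(\bu,x)\,T(\bu,z)\big]\le\eta \]
for every list $\bu$ of at most $H$ further Bohr pieces and all functions $S,T$ with values in $[0,1]$. The next proposition converts an
increment on a rectangle into an increment on a refinement. It is essential that only $d$ characters are added, however many are already
present.
\begin{prop} \label{pflat}
Let $(J,\Theta)$ be a frame of order $j\le D-10$, let $f\colon2^J\to[0,2^K]$, and let $1\le\beta\le2$. Let $x$ have scale $j$ and let $z$
have scale $j+1$ or $j+3$. If $v_{10}^+(f)$ or $v_{10}^-(f)$ is less than $\beta-10/L$, then $f(x+z)$ is $\beta$-flat.
\end{prop}
\begin{proof}
Put $\ee=1/L$, fix a sign, and assume that $f(x+z)$ is not $\beta$-flat. We will show that $f$ reaches $\beta-9\ee$ on $10$-zooms with
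probability $\Gamma^{-8}$, which is more than enough. We will freeze pieces four times. Each time, by Lemma \ref{lrules}(a), the suitable
values have unweighted probability at least $1/\Gamma$. A \textit{density} is a nonnegative function with Bohr average $1$.

\medskip
\noindent\textit{Step 1: passing to a bounded function.} Freeze $\bu$ so that the average witnessing the failure of flatness is at least
$\eta/2$. Normalizing $T$, we get a density $T_1\le\eta^{-2}$ such that
\[ F(x)=\bE_z\,T_1(z)f(x+z) \]
satisfies $F\le\eta^{-3}$ and $\bP(F\ge\beta)\ge\eta^5$. Let $g=\min(F,\beta)$ and $p=H^2$. Then
\[ \bE\big[F^p(g-\beta+2\ee)\big]\ge\ee\eta^5\beta^p-2(\beta-\ee)^p\ge\eta^6. \]
Let $R$ be a Bohr piece of scale $j+4$ and let $y\subseteq R$ be one of scale $j+5$. We may replace $x$ by $x+y$ in the last average.
Absorbing $R-y$ into $z$ gives
\[ F(x+y)\approx\bE_z\,T_1(z+R-y)\,f(x+z+R). \]
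Expand the $p$-th power using pieces $z_1,\dots,z_p$. For fixed $R,z_1,\dots,z_p$ the pieces $x,y$ are independent, and the expansion is a
function of $x$ times a function of $y$. Hence, with probability at least $\eta_1=2^{-H^4}$, there are $S(x),T(y)\in[0,1]$, with averages at
least $\eta_1$, such that the mean of $g(x+y)$ with respect to the weight $S(x)T(y)$ is at least $\beta-2\ee$.

Let $Q=H^5$. We apply Jensen's inequality twice, and then average over $R,z_1,\dots,z_p$, on which the integrand no longer depends. For Bohr
pieces $x_i$ of scale $j$ and $y_l$ of scale $j+5$ in the whole ground set, this gives
\[ \bE\prod_{i,l\le Q}g(x_i+y_l)\ge\tfrac12\eta_1^{2Q+1}(\beta-2\ee)^{Q^2}\ge2(\beta-3\ee)^{Q^2}. \]
Remove the factors one at a time. For some $i,l$ and some product $\Pi$ of other factors we must have
$\bE[(g(x_i+y_l)-\beta+3\ee)\Pi]\ge4^{-Q^2}Q^{-2}$. Freeze all the pieces except $x_i$ and $y_l$, keeping half of this average. Then $\Pi$
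becomes a function of $x_i$ times a function of $y_l$. Put $\eta_2=2^{-H^{11}}$. As before, we get a density $T_2\le1/\eta_2$ such that
\begin{equation} \label{ef1}
\bP(\Phi\ge\beta-3\ee)\ge\eta_2,\quad\text{where}\quad\Phi(x)=\min\big\{2,\ \bE_y\,T_2(y)g(x+y)\big\}.
\end{equation}
Since $g\le 2$, the truncation has no effect up to $\approx$.

\medskip
\noindent\textit{Step 2: almost periodicity.} We use the sampling argument of \cite{CS}. Now let $R$ have scale $j+6$, let $w\subseteq R$
have scale $j+7$, and let $\by=(y_1,\dots,y_M)$, where $M=H^{38}$, have scale $j+5$ and lie outside $R$. Absorption gives
\[ \bE_y\,T_2(y+R-w)\approx1\quad\text{and}\quad\bE_y\,T_2(y+R-w)\,g(x+R+y)\approx\Phi(x+w). \]
Call $(R,\by,w)$ \textit{good} if
\[ \bP_x\Big(\Big|\frac1M\sum_{i\le M}g(x+R+y_i)-\Phi(x+w)\Big|>H^{-13}\Big)\le e^{-H^{12}/8}. \]
Exponential moments factorize up to $\approx$, so Hoeffding's inequality is available. It shows that the good triples carry more than half
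of the mass of $\prod_iT_2(y_i+R-w)$. Therefore they have probability at least $\eta_2^M/2$. By the Cauchy--Schwarz inequality, $(R,\by,w)$
and $(R,\by,w_0)$ are both good with probability at least $\eta_2^{2M}/5$, where $w_0$ is a second piece like $w$. The sample mean does not
involve $w$. So, forgetting $R$ and $\by$, we see that with probability at least $\eta_2^{2M}/6$,
\begin{equation} \label{ef2}
\bP_x\big(|\Phi(x+w)-\Phi(x+w_0)|>2H^{-13}\big)\le3e^{-H^{12}/8}.
\end{equation}
Freeze $w_0$ so that the set of those $w$ that satisfy \eqref{ef2} has probability at least $2^{-H^{50}}$. Let $T_3$ be its normalized
indicator. Put $l=H^{12}$ and
\[ G(x)=\bE_{w_1,\dots,w_l}\,T_3(w_1)\cdots T_3(w_l)\,\Phi(x+w_1+\dots+w_l). \]
Let $w_i,w_i'$ be drawn with density $T_3$. Replace $w_i$ by $w_i'$ one at a time, each time absorbing the other summands into $x$ and using
\eqref{ef2} twice. We find that $\Phi(x+\sum w_i)$ and $\Phi(x+\sum w'_i)$ differ by at most $4/H$, except with probability
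$7le^{-H^{12}/8}$. Since $\sum w_i'$ can be absorbed into $x$, \eqref{ef1} implies
\begin{equation} \label{ef3}
\bP(G\ge\beta-5\ee)\ge\eta_2/2.
\end{equation}

\medskip
\noindent\textit{Step 3: the new characters.} Apply Lemma \ref{lboch} to $h=\sqrt\omega\,\Phi/2$, where $\omega$ is the weight at scale $j$,
and freeze the probes. Remove from $\sigma$ those $\phi$ for which $\ave|\phi(U+W)-\phi(U)\phi(W)|>\xi^2$; their mass is at most $\xi^2$.
Then multiply $\sigma$ by $4/\ave\,\omega$. The resulting measure has mass at most $5$.

The law of a sum of at most $l+1$ pieces of scales at least $j+7$ is at most $H^{O(1)}$ times the law of a probe. Moreover, if these pieces
are small, then adding them to $x$ almost always changes $\omega(x)$ by a factor $1+O(\zeta)$. Let $V$ be empty, or a small piece of scale at
least $j+8$. Expanding $G$ and using \eqref{eb1} and \eqref{eb2}, we get
\begin{equation} \label{ef4}
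\bE_x\,G(x+V)G(x)\approx\int\phi(V)\,|\bE[T_3\phi]|^{2l}\,d\sigma .
\end{equation}
Here and below, $\bE[T_3\phi]$ and similar averages are taken over $w$.

Call $\phi$ in the support of $\sigma$ \textit{large} if $|\bE[T_3\phi]|\ge1/2$. Write $\phi^{-1}$ for $\bar\phi$. Call large functions
$\phi_1,\dots,\phi_s$ \textit{dissociated} if $|\bE\prod_i\phi_i^{e_i}|\le3^{-d}$ for every nonzero $e\in\{-1,0,1\}^s$. Suppose that this is
the case and that $s\le d$. Choose unimodular $c_i$ with $c_i\bE[T_3\phi_i]\ge1/2$. By Jensen's inequality and convexity,
\[ 2^{-H^{50}}e^{s/4}\le\bE\exp\Big(\tfrac12\sum_i\operatorname{Re}c_i\phi_i\Big)\le
\bE\prod_i\big(\cosh\tfrac12+\sinh\tfrac12\operatorname{Re}c_i\phi_i\big)\le2e^{s/8}. \]
Thus $s<d$. Fix a maximal dissociated family $\phi_1,\dots,\phi_s$.

If $\phi$ is large, then $\ave|\phi(w)|\ge\Lambda^{-2}$. For a piece $V$ of scale at least $j+8$, Lemma \ref{lhide} and approximate
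multiplicativity show that both $\ave|\phi(w)|$ and $\ave|\phi(w)|\,\ave|\phi(V)|$ are within $H^{O(1)}\xi^2$ of $\ave|\phi(w+V)|$. Hence
$\ave(1-|\phi(V)|)\le\Lambda^3\xi^2$. It follows that adding the phases $\phi_i/|\phi_i|$ to $\Theta$ (with the value $1$ where $\phi_i$
vanishes) produces a frame $\mathcal F'$ of order $j+8$.

Let $\phi$ be large. By maximality, either $\phi$ is one of the $\phi_i$, or some product $\psi=\phi\prod_i\phi_i^{e_i}$ satisfies
$|\bE\psi|>3^{-d}$. If $V$ is small, then $\bE\psi\approx\bE_w\psi(w+V)\approx\psi(V)\,\bE\psi$. In both cases,
$|\phi(V)-1|\le4^d\sqrt\zeta$ for almost all $V$ that are small in $\mathcal F'$. We also have $\bE_xG(x+V)^2\approx\bE_xG(x)^2$, and the
functions that are not large contribute at most $5\cdot4^{-l}$ to \eqref{ef4}. By Fubini's theorem we conclude that
\begin{equation} \label{ef5}
\bE_x|G(x+V)-G(x)|^2\le2^{-l}
\end{equation}
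for almost all $V$ that are small in $\mathcal F'$.

\medskip
\noindent\textit{Step 4: returning to $f$.} In $\mathcal F'$ take a Bohr piece $R$ of scale $j+9$ and a Bohr piece $V\subseteq R$ of scale
$j+10$. Estimate \eqref{ef5} applies both to $V$ and to $R-V$. Together with \eqref{ef3} and Lemma \ref{lrules}, it shows that $G$ reaches
$\beta-6\ee$ with probability $1/\Gamma$, for either sign.

Each of $G,\Phi,F$ is at most an average of translates of the next function in the list $G,\Phi,F,f$, taken with respect to a density
bounded by $2^{H^{62}}$. For almost all zooms $(X,R)$, the translating pieces may be taken outside $X+R$. Adding them to $X$ changes the law
of the zoom by at most $l/N$. So, by Markov's inequality and Lemma \ref{lrules}(a), if one function in the list reaches $\beta'$ with
probability $\pi\ge\Gamma^{-8}$, then the next one reaches $\beta'-\ee$ with probability $\pi/\Gamma$. Undoing a freezing also costs a
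factor at most $\Gamma$. We perform these seven operations in the reverse order of the construction, and find that $f$ reaches $\beta-9\ee$
with probability $\Gamma^{-8}$.
\end{proof}
The last two lemmas concern Bohr pieces $x,z$ and functions $\nu(x),\sigma(z),f(x,z)$ with values in $[0,2^{2K}]$, where $\bE\nu\le2$ and
$\bE\sigma=1$. We put $p=2L^7$, $\bar f(x)=\bE_z\,\sigma(z)f(x,z)$, and
\[ \langle x,x'\rangle=\bE_z\,\sigma(z)f(x,z)f(x',z),\qquad M_P=\bE\big[\nu(x)\nu(x')\langle x,x'\rangle^P\big]. \]
First we record the positivity argument of \cite{KM,KLM}.
\begin{lem} \label{lpos}
Let $1/L\le\ee\le1/100$ and $P=\lceil p/\ee\rceil$. Assume that $M_P\le(1+\ee)^P$ and that $\bar f\ge1-\ee$ on the support of $\nu$. Then
$u=f/\bar f-1$ satisfies
\[ \bE_{z_1,\dots,z_p}\prod_i\sigma(z_i)\Big(\bE_x\,\nu(x)\prod_iu(x,z_i)\Big)^2\le(100\ee)^p. \]
\end{lem}
\begin{proof}
Let $m_s\ge0$ be the left side with $s$ in place of $p$. Changing the order of averaging, we get
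\[ m_s\approx\bE\Big[\nu(x)\nu(x')\Big(\frac{\langle x,x'\rangle}{\bar f(x)\bar f(x')}-1\Big)^s\Big]. \]
Therefore $\ee^{-p}m_p\le\sum_s\binom Psm_s\le(1-\ee)^{-2P}M_P+1\le100^p$.
\end{proof}
The second lemma is the relative sifting argument. In its hypothesis a much larger error is allowed on the side of $z$ than on the side
of $x$.
\begin{lem} \label{lsift}
Let $1/L\le\ee\le1/100$, and let $f\le2^Lg$, where $g\le2^K$ is $2$-flat. Assume that for every $\lambda(x')\in[0,2^{3K}]$ with
$\bE\lambda=1$ and all $S(x',x),T(x',z)\in[0,1]$ we have
\begin{equation} \label{eq}
\bE[\lambda\nu\sigma fST]\le(1+\ee)\bE[\lambda\nu\sigma ST]+2^{-L^4}\bE[\lambda\nu S]+2^{-L^{11}/3},
\end{equation}
where $\nu$ and $f$ are evaluated at $x$ and $(x,z)$. Then $M_P\le(1+10\ee)^P$ for $p\le P\le L^9$.
\end{lem}
\begin{proof}
Let $G(x,x')$ be the indicator of $\langle x,x'\rangle>1+7\ee$, and let $\theta=\bE[\nu(x)\nu(x')G]$. We claim that $\theta<2^{-L^{11}/10}$.
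Suppose not. Put $h(x')=\bE_x[\nu G]$. The set of those $x'$ with $h(x')\ge\theta/4$ has $\nu$-mass at least $\theta/6$. Let $\lambda$ be the
normalized restriction of $\nu$ to this set, and on this set let
\[ \Delta(x',z)=\bE_x[\nu(x)G(x,x')f(x,z)]/h(x'). \]
The following averages are over $x'$ and $z$. By the definition of $G$, we have $\bE[\lambda\sigma f\Delta]\ge1+7\ee-\sqrt\zeta$. By
\eqref{eq} with $T=1$, we have $\bE[\lambda\sigma f]\le1+2\ee$.

Apply \eqref{eq} with $S=\theta G/(4h)$ and with $T$ the indicator of $\Delta>1+2\ee$. It shows that this event has $\lambda\sigma$-mass at
most $2L\cdot2^{-L^4}$. In the same way, the flatness of $g$ shows that the event $\Delta>2^{L+2}$ has mass at most $2^{O(K)}\eta$. Hence,
for $s=L^2$,
\[ \bE[\lambda\sigma\Delta^s]\le2(1+2\ee)^s. \]
Expanding $\Delta^s$ with pieces $x_1,\dots,x_s$ expresses it as an average of products of a nonnegative function of $x'$ and a nonnegative
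function of $z$. By flatness again, $\bE[\lambda\sigma g\Delta^s]\le5(1+2\ee)^s$. H\"{o}lder's inequality now yields
\[ \bE[\lambda\sigma f\Delta]\le(1+2\ee)\big(2^L\,\bE[\lambda\sigma g\Delta^s]\big)^{1/s}\le1+6\ee. \]
This contradiction proves the claim.

Finally, using flatness once for $g(x,z)$ and once for $g(x',z)$, we see that the event $\langle x,x'\rangle>2^{2L+3}$ has
$\nu(x)\nu(x')$-mass at most $2^{O(K)}\eta$. Consequently
\[ M_P\le5(1+7\ee)^P+2^{(2L+3)P}\theta+2^{O(KP)}\eta\le(1+10\ee)^P. \qedhere \]
\end{proof}


\section{Proof of Theorem \ref{t1}}

We need two more numerical invariants, $\kappa=L^{-5}$ and $\vartheta=L^{-6}$. The \textit{standard word} of a frame $(J,\Theta)$ of order
$j$ is the random element of $[3]^J$ that has the letter $1$ on $a_1$, the letter $2$ on $a_2$ and the letter $3$ elsewhere, where $a_1,a_2$
are Bohr pieces of scale $j$.

A \textit{system} consists of a frame, a set $A\subseteq[3]^J$, and families $B_1,B_2,B_3\subseteq2^J$. We evaluate $B_i$ at a word by
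evaluating it at the set of positions of the letter $i$. In this way $B_i$ becomes a set of words that is insensitive to the other two
letters. Averaging over the standard word, we define the \textit{size} $\mu$ and the \textit{quality} $q\le1$ of the system by
\[ \mu=\bE[B_1B_2],\qquad q=\frac{\bE[AB_1B_2B_3]}{\bE[B_1B_2B_3]^{1-\kappa}\,\bE[B_1B_2]^{\kappa}}, \]
with $q=0$ if the numerator vanishes. Both results of the introduction follow from the next proposition.
\begin{prop} \label{pmain}
Consider a system on $J$, with set $A$, of order $j\le D-L^{51}$, quality $q\ge2^{-L}$ and size $\mu\ge2^{-L^{19}}$. Then there are
$J'\subseteq J$, a variable word $\ell$ on $J-J'$, and a system on $J'$ of order at most $j+L^{51}$, quality at least $q^3/4$ and size at
least $2^{-10L^{18}}\mu^2$, whose set $A'$ satisfies $\ell(i)\con x\in A$ for all $i\in[3]$ and $x\in A'$.
\end{prop}
\begin{proof}[Proof of Theorem \ref{t1}]
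Let $L$ be the maximum of $\lceil3^m\log_2(4/\delta)\rceil$ and a large absolute constant. Let $n\ge2^{H^{200}}$ and let $A\subseteq[3]^n$
have density at least $\delta$. Choose a random set $J\subseteq[n]$ of size $n_0=Nt_0\le2^{H^{193}}$. Put on $J$ the standard word of the
frame $(J,\varnothing)$ of order $0$, and put uniform letters elsewhere.

The law of this word is invariant under permutations, so its distance from the uniform measure is determined by the numbers of occurrences
of the letters. Adjoining a prescribed letter, instead of a uniform one, to $s$ uniform letters changes the law of these numbers by at most
$s^{-1/2}$ in total variation. Indeed, the likelihood ratio is $3/(s+1)$ times the number of occurrences of that letter. So the distance is
at most $n_0/\sqrt{n-n_0}\le\delta/2$. Fixing $J$ and the letters outside $J$, and taking $B_i=2^J$, we obtain a system of order $0$, size
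$1$ and quality at least $\delta/2$.

We apply Proposition \ref{pmain} $m$ times. After $s\le m$ steps the quality is at least $2(\delta/4)^{3^s}\ge2^{-L}$, the size is at least
$2^{-10\cdot2^sL^{18}}\ge2^{-L^{19}}$, and the order is at most $sL^{51}$. So the hypotheses remain valid. The $m$ variable words, with
distinct variables, together with any word of the last set generate an $m$-dimensional subspace of $A$. Since $H^{200}=L^{8000}$, the
theorem follows.
\end{proof}
\begin{proof}[Proof of Corollary \ref{c2}]
We use color focusing; compare \cite{GS,JLLOS}. Let $L$ be the maximum of $\lceil3^r\log_2(2r^2)\rceil$ and a large absolute constant, and let
$n\ge Nt_0$. Some color class $A_0\subseteq[3]^n$ gives a system of order $0$, size $1$ and quality at least $1/r$. We apply Proposition
\ref{pmain} $r$ times. After the $s$-th application we pass to a subset $A_s$ on which the color of $\ell_1(4)\con\cdots\con\ell_s(4)\con x$
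is a constant $c_s$, losing at most a factor $r$ in the quality. The quality is then at least $2r(2r^2)^{-3^s}\ge2^{-L}$.

Choose $x\in A_r$ and $0\le s<s'\le r$ with $c_s=c_{s'}$. Substitute $4$ in $\ell_1,\dots,\ell_s$, a common variable in
$\ell_{s+1},\dots,\ell_{s'}$, and $1$ in the remaining variable words, and append $x$. The letters $1,2,3$ give words of color $c_s$, and the
letter $4$ gives a word of color $c_{s'}$.
\end{proof}

\subsection{Proof of Proposition \ref{pmain}}

We first pass to a system of nearly maximal quality. A \textit{section} of $A$ is obtained by fixing the letters in some coordinates. Let
$q_i$ be the supremum of the qualities of the systems whose set is a section of $A$, whose order is at most $j+iL^{43}$, and whose size is at
least $2^{-iL^{11}}\mu$. Since $2^{-L}\le q_0\le q_1\le\dots\le1$, there is $i<3L^7$ with $q_{i+1}\le(1+\vartheta/3)q_i$. Among the systems
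that define $q_i$, choose one of quality at least $\max\{q,\,q_{i+1}/(1+\vartheta)\}$.

\textit{From now on $J,A,B_i,j,q,\mu$ refer to this system.} We have raised the order by at most $3L^{50}$ and lost a factor at most
$2^{3L^{18}}$ in the size. So it is enough to find a new system of order at most $j+L^{43}$, quality at least $q^3/4$ and size at least
$2^{-L^7}\mu^2$. Define $\tau$ and $\alpha$ by $\bE[B_1B_2B_3]=\tau\mu$ and $\bE[AB_1B_2B_3]=\alpha\tau\mu$. Then
\[ q=\alpha\tau^\kappa,\qquad\alpha\ge2^{-L},\qquad\alpha\tau\ge q^{1/\kappa}\ge2^{-L^6}. \]

By a \textit{face} we mean a random word in $[3]^J$ of the following kind. We take a frame of order $j'\le j+L^{43}-3$ on a subset of $J$ and
fix the letters outside this subset. Two of the letters occupy Bohr pieces of scale $j'$ or $j'+1$, and the third letter fills the rest. The
face is \textit{standard} if it uses the standard word of its frame.

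For every face and all functions $h_1,h_2,h_3\colon2^J\to[0,1]$, evaluated at words like $B_1,B_2,B_3$, we have
\begin{equation} \label{emax}
\bE[Ah_1h_2h_3]\le(1+\vartheta)\,q\,\bE[h_1h_2h_3]^{1-\kappa}\,\bE[h_1h_2]^\kappa+2^{1-L^{11}}\mu.
\end{equation}
Indeed, for indicator functions and standard words of order at most $j+L^{43}$, this holds with half the error term by the choice of our
system. By H\"{o}lder's inequality it passes to mixtures, and so to all $h_i$. In a general face, take a Bohr piece $R$ of scale $j'+2$
disjoint from the two given pieces, and put on $R$ the standard word of its frame. By absorption this does not change averages, up to
$\approx$. So the face may be treated as a mixture of standard words of order $j'+3$. By Lemma \ref{lrules}(d), the inequality also holds,
almost always, after a piece is frozen.

It is convenient to linearize \eqref{emax}. We set
\[ \varphi=(1+\vartheta)\Big((1-\kappa)\frac{B_3}{\tau}+\kappa\Big)-\frac{AB_3}{\alpha\tau}, \]
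and we note that $\bE[B_1B_2\varphi]=\vartheta\mu$ for the standard word of our system.
\begin{lem} \label{ldef}
For every face and all $h_1,h_2\colon2^J\to[0,1]$ the following hold.
\begin{enumerate}
\item[(a)] $\bE[h_1h_2\varphi]\ge-\vartheta^2\mu$.
\item[(b)] If $e=\bE[h_1h_2]\ge\mu/L$ and $\bE[h_1h_2\varphi]\le o(\kappa)e$, then $\bE[h_1h_2B_3]=(1+o(1))\tau e$ and
$\bE[h_1h_2AB_3]=(1+o(1))\alpha\tau e$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\bE[h_1h_2B_3]=t\tau e$. By \eqref{emax},
\[ \bE[h_1h_2\varphi]\ge(1+\vartheta)\big((1-\kappa)t+\kappa-t^{1-\kappa}\big)e-\vartheta^2\mu. \]
The function of $t$ in parentheses is convex and nonnegative, and it vanishes at $1$. This gives (a). Divided by $\kappa$, it tends to
$t\ln t-t+1$. So $t=1+o(1)$ in part (b), and the last assertion follows from the definition of $\varphi$.
\end{proof}
We call a family $B$ \textit{$k$-spread} in a frame if $v_l^+(B)\le(1+o(1))\bE B$ for $2\le l\le k$. Our next task is to make $B_1$ and $B_2$
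spread at the same time. The family $B_3$ is left unchanged.
\begin{lem} \label{lspread}
There is a standard face of order at most $j+L^{43}/2$, and there are $15$-spread families $B_1,B_2$ in its frame, such that the numbers
$\beta_i=\bE B_i$ satisfy $\beta_1\beta_2\ge\mu/100$ and $\bE[B_1B_2\varphi]\le O(\vartheta)\beta_1\beta_2$.
\end{lem}
\begin{proof}
We describe an operation that will be performed twice. Suppose that we have a standard face with $\beta_1\beta_2\ge\mu/20$ and
$\bE[B_1B_2\varphi]\le C\vartheta\beta_1\beta_2$, where $C\ge1$ is a constant, and let $k_0$ be given. Remove from $B_1$ all $a_1$ with
$\bE_{a_2}[B_2\varphi]>3C\vartheta\beta_2$. By Lemma \ref{ldef}(a), applied to the remaining family $B$, we have $\bE B\ge\beta_1/2$.

Choose $k\in[2,3k_0KL]$ maximizing $v_k^+(B)(1+1/L)^{-k/k_0}$. By Lemma \ref{lzoom}(a), we have $k\le2k_0KL$ and
$v_k^+(B)\ge(1-1/L)\beta_1/2$. Moreover, $v^+_{k+l}(B)\le(1+1/L)v_k^+(B)$ for $l\le k_0$. With probability at least $\gamma_k$, a $k$-zoom
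$(X,R)$ has a refinement in which
\[ \beta_1':=\bE B^+\ge(1-1/L)v_k^+(B)\ge\beta_1/3. \]
Let $Y$ be a further piece of the same scale as $X$. By Lemma \ref{lzoom}(b) and Markov's inequality, we can select such a zoom with three
more properties. It is not exceptional for $B$. The pair $(Y,R)$ is exceptional for $B_2$ with conditional probability at most
$\Gamma^{-1/2}$. Finally, for almost all $a_1,a_2\subseteq R$ with $a_2$ small, Lemma \ref{lrules}(b) allows us to absorb $a_2$ into $Y$, and
to ignore $R-a_1-a_2$, in the averages of $B_2$ and of $B_2\varphi$ with the letter $1$ on $X+a_1$.

The family $B^+$ is $k_0$-spread in the refinement. Now let $Y$ be a Bohr piece. Putting $1$ on $X$, $2$ on $Y$ and $3$ on the other free
coordinates outside $R$, we get a standard face on $R$ that depends on $Y$. Let $\beta_2(Y)$ be the average of $B_2$ in this face. By our
selection,
\begin{equation} \label{es}
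\bE_Y\beta_2(Y)\approx\beta_2\quad\text{and}\quad\bE_Y\bE[B^+B_2\varphi]\le4C\vartheta\beta_1'\beta_2,
\end{equation}
and $(Y,R)$ is exceptional for $B_2$ with probability at most $\zeta$.

First we perform the operation on our system, with $C=2$ and $k_0=40KL$. By \eqref{es} there is $Y$ with
\[ \bE[B^+B_2\varphi]\le8C\vartheta\beta_1'\beta_2(Y)-3C\vartheta\beta_1'\beta_2. \]
Lemma \ref{ldef}(a) forces $\beta_2(Y)\ge\beta_2/3$. We have thus reached the initial situation again, with $C=16$ and with a first family
that is $40KL$-spread. We rename the data accordingly.

Next we perform the operation with the letters $1$ and $2$ interchanged and with $k_0=15$. This makes the second family $15$-spread. Since
$k+15\le40KL$, for nonexceptional $(Y,R)$ the new first family has $v_l^+\le(1+o(1))\beta_1$ for $l\le15$. By Lemma \ref{lzoom}(a), also
$\beta_1(Y)\le(1+o(1))\beta_1$. But $\bE_Y\beta_1(Y)\approx\beta_1$. So, with probability $1-o(1)$, we have $\beta_1(Y)=(1+o(1))\beta_1$ and
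the first family is $15$-spread. By \eqref{es}, Lemma \ref{ldef}(a) and Markov's inequality, one of these $Y$ also satisfies the required
estimate for $\varphi$. The order has increased by $O(K^2L^2)$ in all.
\end{proof}
We now work in the frame given by Lemma \ref{lspread}. We denote its ground set again by $J$ and its order by $j$, and we suppress the fixed
letters. Put $g_i=B_i/\beta_i\le2^K$ for $i=1,2$. By Lemma \ref{ldef}(b),
\begin{equation} \label{etau}
\bE[g_1g_2B_3]=(1+o(1))\tau .
\end{equation}
By Proposition \ref{pflat}, the function $g_i(x+z)$ is $(1+o(1))$-flat. By Lemma \ref{lzoom}(b) and the same proposition, so is $g_i^-(x+z)$
in the frame on $R$, whenever $(X,R)$ is a nonexceptional $k$-zoom with $k\le5$. If $X$ and $R$ are Bohr pieces, the zoom is exceptional with
probability at most $\zeta$.

Let $U_1,U_2$ be Bohr pieces of scale $j$, let $R$ be a Bohr piece of scale $j+4$, and let $U_3=J-U_1-U_2-R$. Inside $R$ take Bohr pieces
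$a_1,a_2$ of scale $j+5$ and $a_3$ of scale $j+6$. Let $\ell$ be the variable word with the letter $i$ on $U_i+a_i$ for $i\in[3]$, and with
the variable on the rest of $R$. The word $\ell(i)$ does not depend on $a_i$. It is a face when $U_1,U_2,R$ are fixed. When they are random,
absorption shows that averages over $\ell(i)$ agree, up to $\approx$, with averages over the standard word. We set
\[ \beta_3=\bE_{a_3}B_3(U_3+a_3). \]
The following lemma shows that $\beta_3$ cannot typically exceed $\tau$.
\begin{lem} \label{lthird}
We have $\bE_{U_1,U_2,R}\min\{\beta_3/\tau,2\}\le1+o(1)$.
\end{lem}
\begin{proof}
Let $R'$ be a Bohr piece of scale $j+1$, and let $x,z\subseteq R'$ be Bohr pieces of scales $j+2$ and $j+3$. Put $X=U_1+R'-x$ and
\[ m_1=\bE_z\,g_1(X-z),\qquad m_2=\bE_z\,g_2(U_2+z),\qquad F=\bE_z\,g_1(X-z)g_2(U_2+z). \]
In the definition of $m_2$ we let $z$ range over $J-U_2$; by Lemma \ref{lrules}(c) this is immaterial. Each $m_i$ has mean $\approx1$. By
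flatness, its integral over any level set $\{m_i\ge t\}$ exceeds the probability of that set by at most $o(1)$. So there is $\ee=o(1)$ such
that $m_1,m_2\ge1-\ee/2$ with probability $1-o(1)$. Let $\nu_i$ be the indicator of $m_i\ge1-\ee$.

If $f\le2^K$ is $(1+o(1))$-flat, $\nu\le1$ and $\sigma=1$, then expanding $M_P$ and removing its $2P$ factors one at a time gives
$M_P\le(1+o(1))^P$ for $P\le L^9$. After enlarging $\ee$, we may therefore apply Lemma \ref{lpos} to $g_1(U_1+R'-x-z)$ in the frame on $R'$,
and to $g_2(U_2+z)$ in the frame on $J$. Let $u_1,u_2$ be the corresponding balanced functions. Then
\[ \bE\Big[\nu_1\nu_2\Big(\frac F{m_1m_2}-1\Big)^p\Big]\approx
\bE\Big[\Big(\bE_x\,\nu_1\prod_{i\le p}u_1(x,z_i)\Big)\Big(\bE_{U_2}\,\nu_2\prod_{i\le p}u_2(U_2,z_i)\Big)\Big]. \]
By the Cauchy--Schwarz inequality, this is at most $2(100\ee)^p$. Thus $F\ge(1-o(1))\nu_1\nu_2$ outside an event of probability at most
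$2^{-p}=o(\tau)$. The word with $1$ on $X-z$, $2$ on $U_2+z$ and $3$ elsewhere has the same averages as the standard word, up to $\approx$.
So \eqref{etau} gives
\[ \bE\big[\nu_1\nu_2\,B_3(J-X-U_2)\big]\le(1+o(1))\tau. \]
In this inequality we may replace $U_2$ by $U_2+R-a_3$. This leaves $m_2$ unchanged up to $\approx$, because $R-a_3$ is absorbed into $z$.
Hence, if $\beta_3$ is computed with $X$ in place of $U_1$, its integral over the event $m_1,m_2\ge1-\ee/2$ is at most $(1+o(1))\tau$. This
event has probability $1-o(1)$, and the lemma follows by absorbing $R'-x$ into $U_1$.
\end{proof}
We can now count the lines and build the new system.
\begin{proof}[Proof of Proposition \ref{pmain}]
Put $\nu_i(a_i)=g_i(U_i+a_i)$ for $i=1,2$. We claim that with probability $1-o(1)$ the triple $(U_1,U_2,R)$ has the following properties.
\begin{enumerate}
\item[(i)] The function $g_2(\ell(2))$ of $(a_1,a_3)$ and the function $g_1(\ell(1))$ of $(a_2,a_3)$ are $(1+o(1))$-flat.
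\item[(ii)] $\bE\nu_1$ and $\bE\nu_2$ are $1+o(1)$, and so is $\bE[g_1g_2]$ in each of the faces $\ell(1),\ell(2),\ell(3)$.
\item[(iii)] In each of these faces $\bE[g_1g_2\varphi]\le\sqrt L\,\vartheta=o(\kappa)$. Consequently, $\bE[g_1g_2B_3]=(1+o(1))\tau$ and
$\bE[g_1g_2AB_3]=(1+o(1))\alpha\tau$.
\item[(iv)] $\beta_3=(1+o(1))\tau$.
\end{enumerate}
Property (i) holds when the $5$-zooms $(U_i,R)$ are not exceptional. In that case the quantities in (ii) are at most $1+o(1)$, by Lemma
\ref{lzoom} and (i). Their means are $\approx1$, and (ii) follows. Property (iii) follows from Lemmas \ref{ldef} and \ref{lspread} and
Markov's inequality. Properties (i)--(iii), applied to the face $\ell(2)$, give $\beta_3\ge(1-o(1))\tau$. Lemma \ref{lthird} then yields (iv).

Fix such a triple. Put $\sigma(a_3)=B_3(U_3+a_3)/\beta_3$ and
\[ f_1(a_1,a_3)=\frac{(Ag_2)(\ell(2))}{\alpha},\quad f_2(a_2,a_3)=\frac{(Ag_1)(\ell(1))}{\alpha},\quad
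f_3(a_1,a_2)=\frac{(AB_3)(\ell(3))}{\alpha\tau}. \]
We check that $\nu_1,\sigma,f_1$ and $g=g_2(\ell(2))$ satisfy \eqref{eq} with $\ee=o(1)$. Freeze the piece $x'$ that appears there, giving it
the letter $2$. Apply \eqref{emax} in the face $\ell(2)$ to $B_1S$, $B_2$ and $B_3T$, and divide by $\alpha\tau\beta_1\beta_2$. By (iv),
\[ \bE[\nu_1\sigma f_1ST]\le(1+o(1))\,\bE[\nu_1\sigma gST]^{1-\kappa}\,\bE[\nu_1gS]^\kappa+2^{-L^{11}/2}. \]
Now use the inequality $u^{1-\kappa}v^\kappa\le2^{2/L}u+2^{-2(1-\kappa)L^4}v$, average over $x'$ with density $\lambda$, and remove $g$ by (i).
This proves \eqref{eq}. The same argument applies to $\nu_2,\sigma,f_2$. By Lemma \ref{lsift}, in both cases $M_P\le(1+o(1))^P$ for
$p\le P\le L^9$.

For $i=1,2$ we have $\bE[\nu_i\bar f_i]=1+o(1)$ by (iii) and (iv). Comparing this with \eqref{eq} for $T=1$, we find $\ee=o(1)$ such that the
restriction $\nu_i'$ of $\nu_i$ to $\{\bar f_i\ge1-\ee\}$ has average $1-o(1)$. After enlarging $\ee$, Lemma \ref{lpos} applies to
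$\nu_i',\sigma,f_i$. Let $F(a_1,a_2)=\bE_{a_3}[\sigma f_1f_2]$. As in the proof of Lemma \ref{lthird}, the Cauchy--Schwarz inequality gives
\[ \bE\Big[\nu_1'\nu_2'\Big(\frac F{\bar f_1\bar f_2}-1\Big)^p\Big]\le2(100\ee)^p. \]
So $F\ge1-o(1)$ outside a set of $\nu_1'\nu_2'$-mass at most $2^{-p}=o(\alpha\tau)$.

The difference $\nu_1\nu_2-\nu_1'\nu_2'$ is a sum of two products of nonnegative functions. By (iii) and Lemma \ref{ldef}(a), it follows that
$\bE[\nu_1'\nu_2'\varphi]\le o(\kappa)$ in the face $\ell(3)$. Lemma \ref{ldef}(b) then gives $\bE[\nu_1'\nu_2'f_3]=1+o(1)$. Since
$f_3\le1/(\alpha\tau)$, we conclude that $\bE[\nu_1\nu_2\sigma f_1f_2f_3]\ge1-o(1)$.

For a set $E$ of words, let $E^*$ be the indicator of the event that all three points of $\ell$ lie in $E$. What we have just shown is the
first of the following estimates:
\begin{equation} \label{ecount}
\begin{aligned}
\bE[A^*B_1^*B_2^*B_3^*]&\ge(1-o(1))\,\alpha^3\tau^2\beta_1^2\beta_2^2,\\
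\bE[B_1^*B_2^*B_3^*]&\le(1+o(1))\,\tau^2\beta_1^2\beta_2^2,\\
\bE[B_1^*B_2^*]&\le(1+o(1))\,\beta_1^2\beta_2^2 .
\end{aligned}
\end{equation}
For the other two, remove the factors $g_2(\ell(2))$ and $g_1(\ell(1))$ by (i), and then use (ii)--(iv).

Finally, take a further Bohr piece $J'\subseteq R$ of scale $j+7$, and replace the variable on $J'$ by the standard word of the frame on $J'$.
The three parts of $J'$ are absorbed into $a_1,a_2,a_3$, so \eqref{ecount} remains true. Fix $a_1,a_2,a_3$ and $J'$. The restriction of $\ell$
to $J-J'$ is a variable word, because $|R|\ge\sqrt N\,t_{j+5}$. Almost always, the sets $A^*,B_1^*,B_2^*,B_3^*$ define a system of order $j+8$
on $J'$. Since $\alpha^3\tau^{2\kappa}\ge q^3$, H\"{o}lder's inequality and \eqref{ecount} show that the average over these systems of
\[ \bE[A^*B_1^*B_2^*B_3^*]-\tfrac14q^3\,\bE[B_1^*B_2^*B_3^*]^{1-\kappa}\,\bE[B_1^*B_2^*]^\kappa \]
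is at least $\frac12\alpha^3\tau^2\beta_1^2\beta_2^2\ge2^{-L^7}\mu^2$. Hence one of them has quality at least $q^3/4$ and size at least
$2^{-L^7}\mu^2$. We add to its variable word all the letters that were fixed along the way, and the proposition is proved.
\end{proof}


\end{document}
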